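\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newtheorem*{thma}{Theorem~A}
\newtheorem*{thmb}{Theorem~B}
\newtheorem*{thmc}{Theorem~C}
\newtheorem*{cora}{Corollary~1}
\newtheorem*{corb}{Corollary~2}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{q}[theorem]{Question}

\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\hull}{Hull}
\newcommand\sd{\mathbin{\triangle}}
\renewcommand\mid{\mathrel{|}\allowbreak}
\def\s{\subseteq}

\subjclass[2010]{Primary 03E05; Secondary 03E35, 03E17, 03E55}

\title{Higher Souslin trees from squares alone}
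\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that $\square_{\aleph_1}$ and $\square_{\aleph_2}$ together entail the existence of an $\aleph_3$-Souslin tree, regardless of cardinal arithmetic.
More generally, the Souslin hypothesis at any regular cardinal above $\aleph_2$ has large cardinal strength.

We also show that $\square_{\aleph_1}$ yields an $\aleph_2$-Souslin tree whenever some set of at most $\aleph_2$ reals is nonmeager.
Thus, if $2^{\aleph_0}\le\aleph_2$ and there are no $\aleph_2$-Souslin trees, then $\aleph_2$ is a Mahlo cardinal in $L$.
\end{abstract}
\maketitle

\section{Introduction}
Mitchell \cite{mitchell} and Laver and Shelah \cite{LS} used a weakly compact cardinal to obtain models with no $\aleph_2$-Souslin trees,
and their methods apply to higher cardinals as well.
It is a longstanding problem whether large cardinals are needed for such results; see the introduction of \cite{LHR}.
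The known lower bounds at successor cardinals come in two kinds.
The first assumes the instance of the generalized continuum hypothesis immediately below the height of the tree.

\begin{fact}\label{fact1} Suppose that $\lambda$ is uncountable and $2^\lambda=\lambda^+$. There is a $\lambda^+$-Souslin tree in each of the following cases:
\begin{enumerate}
\item \cite{jensen,diamonds} $\square_\lambda$ holds;
\item \cite{paper24} $\square(\lambda^+)$ and $\mathsf{GCH}$ hold;
\item \cite[Theorem~A]{ideal} $\square(\lambda^+)$ holds and $\mathfrak b\le\lambda<\aleph_\omega$.
\end{enumerate}
\end{fact}

The second assumes the instance one cardinal further down.

\begin{fact}\label{fact2} Suppose that $2^\mu=\mu^+$ and there are no $\mu^{++}$-Souslin trees. Then:
\begin{enumerate}
\item \cite{SS} $\mu^{++}$ is inaccessible in $L$;
\item \cite[Theorem~A]{LHR} if $\mu$ is uncountable, then $\mu^{++}$ is Mahlo in $L$.
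\end{enumerate}
\end{fact}

These results leave open the possibility that, as at $\aleph_1$, all Souslin trees of a given height can be destroyed over $L$
by a cardinal-preserving forcing that makes the relevant powers large.
Our main result rules this out from $\aleph_3$ on. Its statement involves no cardinal arithmetic and no form of diamond.

\begin{thma} Suppose that $\mu$ is a regular uncountable cardinal, $E^{\mu^+}_{<\mu}$ has a nonreflecting stationary subset, and $\square_{\mu^+}$ holds.
Then there is a uniformly coherent $\mu^{++}$-Souslin tree.

In particular, $\square_{\aleph_1}$ and $\square_{\aleph_2}$ together yield an $\aleph_3$-Souslin tree.
\end{thma}

The method also applies to successors and double successors of singular cardinals (Theorem~\ref{singular} below), and we get the following lower bounds.
As far as we know, they are the first ones for the Souslin hypothesis at a successor cardinal that make no assumption on the continuum function.

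\begin{cora}
\begin{enumerate}
\item If there are no $\aleph_3$-Souslin trees, then $\aleph_2$ or $\aleph_3$ is Mahlo in $L$.
\item If $L$ has no Mahlo cardinals, then there is a $\lambda^+$-Souslin tree for every cardinal $\lambda\ge\aleph_2$ that is not weakly inaccessible.
\item If $L$ has no inaccessible cardinals, then there is a $\kappa$-Souslin tree for every regular cardinal $\kappa\ge\aleph_3$.
\end{enumerate}
\end{cora}

At $\aleph_2$ we do need a hypothesis besides square, though a mild one.

\begin{thmb} Suppose that $\square_{\aleph_1}$ holds. There is a uniformly coherent $\aleph_2$-Souslin tree in each of the following cases:
\begin{itemize}
\item there is a nonmeager set of reals of size at most $\aleph_2$;
\item $\mathfrak b_{\aleph_1}=\aleph_2$;
\item the universe is an extension of an inner model by a single Cohen real.
\end{itemize}
\end{thmb}

Rinot \cite[Question~6.1]{ideal} asked whether a Cohen real over a model of $\square(\aleph_2)$ always yields an $\aleph_2$-Souslin tree.
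The third case gives a positive answer under the stronger assumption $\square_{\aleph_1}$.
We also improve Fact~\ref{fact2} in two ways. The hypothesis on $2^\mu$ is relaxed,
and a Mahlo cardinal is obtained for $\mu=\aleph_0$, which is the setting of the Laver--Shelah theorem.

\begin{corb} For every infinite cardinal $\mu$, if $2^\mu\le\mu^{++}$ and there are no $\mu^{++}$-Souslin trees, then $\mu^{++}$ is Mahlo in $L$.
\end{corb}

We do not reach a weakly compact cardinal, and we do not know whether $\square_{\aleph_1}$ suffices by itself in Theorem~B.

Without diamond, antichains cannot be predicted and sealed.
Instead, we use a square sequence to define a matrix of coherent trees with $\mu$ rows and $\mu^+$ columns, and show that they cannot all have large antichains.
Whether one given node lies below another depends on only finitely many of the choices made in the definition of a tree,
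and the rows realize all the finite patterns of choices that we need.
The columns give $\mu^+$ many chances, in each row, to guess a single element of a single antichain.
For Theorem~A, the guesses come from the next result.

\begin{thmc} Suppose that $\lambda$ is a regular uncountable cardinal and $E^{\lambda^+}_{<\lambda}$ has a nonreflecting stationary subset.
Then there is a coloring $c:[\lambda^+]^2\rightarrow\lambda^+$ such that, for every cofinal $B\s\lambda^+$, some $s<\lambda^+$ satisfies
$\{c(s,\beta)\mid \beta\in B\setminus(s+1)\}=\lambda^+$.
\end{thmc}

The conclusion is the principle $\mathsf{onto}(J^{\mathrm{bd}}[\lambda^+],\lambda^+)$ of Inamdar and Rinot \cite{IR}, which Sierpi\'nski derived from $2^\lambda=\lambda^+$.

Several ideas below have earlier sources. Arguing that one tree out of many must be Souslin goes back to the super-Souslin trees of Shelah and Stanley \cite{SS}.
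Coherent trees were derived from square sequences by K\"onig and Todorcevic; see \cite{konig,walks}.
The numbers of Section~\ref{numbers} are variations on the meeting numbers of \cite{ideal}.
The proof of Lemma~\ref{hitting} is modeled on that of Shelah's club-guessing theorem for $E^{\lambda^+}_\lambda$ (see \cite{soukup}),
and a nonreflecting stationary set was used for a similar purpose, together with diamond, by Kojman and Shelah \cite{KS}.

\subsection{Notation and preliminaries}
For a set of ordinals $x$, $\acc(x)$ is the set of nonzero $\alpha\in x$ with $\sup(x\cap\alpha)=\alpha$.
The ordinals below $\kappa$ of cofinality $\theta$ form the set $E^\kappa_\theta$, and $E^\kappa_{<\theta}$ is defined likewise.
A stationary $E\s\kappa$ is \emph{nonreflecting} iff $E\cap\gamma$ is nonstationary in $\gamma$ for every $\gamma<\kappa$ of uncountable cofinality.
We write $\sd$ for symmetric difference.
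A downward closed $T\s{}^{<\kappa}2$ is \emph{uniformly coherent} iff, for every $\alpha<\kappa$, $T\cap{}^\alpha2$ is a full equivalence class of ${}^\alpha2$ under equality modulo finite.

A \emph{$\square_\lambda$-sequence} is a sequence $\langle C_\alpha\mid\alpha\in\acc(\lambda^+)\rangle$ such that $C_\alpha$ is a club in $\alpha$ of order-type at most $\lambda$,
and $C_{\bar\alpha}=C_\alpha\cap\bar\alpha$ for all $\bar\alpha\in\acc(C_\alpha)$. For convenience we require that $0\in C_\alpha$.
For some $\tau$, the set $\{\alpha\in E^{\lambda^+}_\omega\mid\otp(C_\alpha)=\tau\}$ is stationary.
It is nonreflecting, since it meets each $\acc(C_\gamma)$ at most once.
By Jensen \cite{jensen}, if $\lambda$ is regular and uncountable and $\square_\lambda$ fails, then $\lambda^+$ is Mahlo in $L$.

We shall use the relation $\theta^+\nrightarrow[\theta^+;\theta^+]^2_{\theta}$, due to Shelah for uncountable $\theta$ and to Moore for $\theta=\aleph_0$, in the following equivalent form.

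\begin{fact}[see \cite{RT}]\label{coloring} For every infinite regular cardinal $\theta$, there is $c:[\theta^+]^2\rightarrow\theta$ such that, for every cofinal $S\s\theta^+$ and every $k<\theta$,
for all large enough $\beta<\theta^+$, some $s\in S\cap\beta$ satisfies $c(s,\beta)=k$.
\end{fact}

\section{Row-meeting numbers}\label{numbers}
In this section, $\theta<\nu$ are infinite cardinals.

\begin{defn} A partial function $z$ from $\theta\times\theta^+$ to $\nu$ \emph{meets $f:\theta\times\theta^+\rightarrow\nu$ in every row}
iff for every $m<\theta$ there is $s<\theta^+$ with $(m,s)\in\dom(z)$ and $z(m,s)=f(m,s)$.
\begin{itemize}
\item $r(\theta,\nu)$ is the least size of a family $\mathcal Z$ of such partial functions, each of size at most $\theta$,
such that every $f:\theta\times\theta^+\rightarrow\nu$ is met in every row by some $z\in\mathcal Z$;
\item $r(\theta)$ abbreviates $r(\theta,\theta^+)$.
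\end{itemize}
\end{defn}

\begin{prop}\label{bounds}
\begin{enumerate}
\item $r(\theta,\nu)\le r(\theta)\cdot\cf([\nu]^{\theta^+},{\s})$. In particular, $r(\theta,\theta^{++})\le r(\theta)\cdot\theta^{++}$;
\item $r(\theta)\le2^\theta$;
\item $r(\aleph_0)\le\non(\mathcal M)$, the least size of a nonmeager set of reals;
\item if $\theta$ is regular, then $r(\theta)\le\mathfrak b_{\theta^+}$;
\item after adding a single Cohen real, $r(\aleph_0)\le\aleph_1$.
\end{enumerate}
\end{prop}
\begin{proof} (1) For each $K$ in a cofinal subfamily of $[\nu]^{\theta^+}$, transport a witness to $r(\theta)$ along a bijection from $\theta^+$ to $K$.

(2) Take all functions from $\theta\times\{0\}$ to $\theta^+$.

(3) For every infinite $\delta<\omega_1$, the product space ${}^{\omega\times\omega}\delta$, with $\delta$ discrete, is homeomorphic to the Baire space.
Fix a nonmeager subset $\mathcal Z_\delta$ of it of size $\non(\mathcal M)$.
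Given $f:\omega\times\omega_1\rightarrow\omega_1$, find an infinite $\delta<\omega_1$ covering $f[\omega\times\omega]$.
The elements of ${}^{\omega\times\omega}\delta$ that meet $f$ in every row form a dense $G_\delta$ set, so one of them lies in $\mathcal Z_\delta$.

(4) Fix an unbounded family $\mathcal G$ in $({}^{\theta^+}\theta^+,{<^*})$, surjections $e_\xi:\theta\rightarrow\xi+1$ for $\xi<\theta^+$, and a coloring $c$ as in Fact~\ref{coloring}.
For $g\in\mathcal G$ and $\beta<\theta^+$, define $z_{g,\beta}$ on $\theta\times\beta$ via
$$z_{g,\beta}(m,s):=e_{g(s)}(c(s,\beta)).$$
Given $f$, pick $g\in\mathcal G$ such that $\sup_{m<\theta}f(m,s)\le g(s)$ for cofinally many $s$.
For every $m<\theta$, there is then $k_m<\theta$ for which $S_m:=\{s\mid f(m,s)=e_{g(s)}(k_m)\}$ is cofinal in $\theta^+$.
For a large enough $\beta$, every $m<\theta$ admits $s\in S_m\cap\beta$ with $c(s,\beta)=k_m$. Then $z_{g,\beta}$ meets $f$ in every row.

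(5) Let $x:\omega\rightarrow\omega$ be Cohen over $V$. In $V$, fix bijections $e_\beta:\omega\rightarrow\beta$ for all infinite $\beta<\omega_1$.
In $V[x]$, let $z_\beta:=e_\beta\circ x\circ e_\beta^{-1}$.
As the forcing is countable, every function from $\omega_1$ to $\omega_1$ in $V[x]$ has a countably infinite subfunction $g\in V$.
By genericity, $g\cap z_\beta\neq\emptyset$ whenever $g\s\beta\times\beta$.
So, for every $f:\omega\times\omega_1\rightarrow\omega_1$ and all large enough $\beta$, the map $(m,s)\mapsto z_\beta(s)$ meets $f$ in every row.
\end{proof}

\section{Hitting without diamond}\label{sechit}
In this section, $\lambda$ is a regular uncountable cardinal and $\kappa:=\lambda^+$.

\begin{defn}\label{deffil}
\begin{itemize}
\item A family $\mathcal B$ of nonempty finite subsets of $\kappa$ is \emph{unbounded} iff $\sup\{\min(b)\mid b\in\mathcal B\}=\kappa$.
\item A \emph{filtration} of $\gamma\in E^\kappa_\lambda$ is the image of a strictly increasing and continuous $\lambda$-sequence of elements of $[\gamma]^{<\lambda}$ whose union is $\gamma$.
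\item For a subfamily $\mathcal G$ of a filtration, a \emph{$\mathcal B$-hit of $\mathcal G$} is a pair $M\subsetneq M^+$ of consecutive elements of $\mathcal G$
such that $M^+\setminus(\sup(M)+1)$ covers an element of $\mathcal B$.
\end{itemize}
\end{defn}

\begin{lemma}\label{hitting} Suppose that $E\s E^\kappa_{<\lambda}$ is stationary, and that $\vec{\mathcal F}=\langle\mathcal F_\gamma\mid\gamma\in E^\kappa_\lambda\rangle$ is such that
each $\mathcal F_\gamma$ is a filtration of $\gamma$ with $\sup(M)\notin E$ for all $M\in\mathcal F_\gamma$.

Then there is $\mathcal D\s[\kappa]^{<\lambda}$, closed under unions of nonempty chains of size less than $\lambda$, such that, for every unbounded $\mathcal B$,
there is $\gamma\in E^\kappa_\lambda$ for which $\mathcal F_\gamma\cap\mathcal D$ has $\lambda$ many $\mathcal B$-hits.
\end{lemma}
\begin{proof} Suppose not. Fix a sequence of surjections $\vec e=\langle e_\beta:\lambda\rightarrow\beta\mid0<\beta<\kappa\rangle$ and a well-ordering $\lhd$ of $H_{\kappa^+}$.
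For $X\s H_{\kappa^+}$, let $\hull(X)$ be the set of elements definable in $(H_{\kappa^+},{\in},{\lhd})$ with parameters from $X$.
For a finite $p\s H_{\kappa^+}$, call $X\s\kappa$ \emph{$p$-closed} iff $\hull(X\cup p)\cap\kappa=X$.

We define $p_n,\mathcal D_n,\mathcal B_n,g_n$ by recursion on $n<\omega$. Let $p_0:=\{\lambda,\vec{\mathcal F},\vec e\,\}$. Given $p_n$, let
$$\mathcal D_n:=\{M\in[\kappa]^{<\lambda}\mid M\text{ is }p_n\text{-closed and }M\cap\lambda\in\lambda\}.$$
This family is closed under unions of nonempty chains of size less than $\lambda$.
So there is an unbounded $\mathcal B_n$ such that each $\mathcal F_\gamma\cap\mathcal D_n$ has fewer than $\lambda$ many $\mathcal B_n$-hits.
Fix $g_n:E^\kappa_\lambda\rightarrow\lambda$ such that
\begin{equation}\label{eqbound}
M\cap\lambda<g_n(\gamma)\text{ whenever }(M,M^+)\text{ is a }\mathcal B_n\text{-hit of }\mathcal F_\gamma\cap\mathcal D_n,
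\end{equation}
and let $p_{n+1}:=p_n\cup\{g_n\}$.

Call a subset of $\kappa$ \emph{fully closed} iff it is $p_n$-closed for all $n$. The intersection of two such sets is again fully closed.
The fully closed ordinals below $\kappa$ form a club, and all of them exceed $\lambda$.
If $\gamma\in E^\kappa_\lambda$ is fully closed, then $\mathcal F_\gamma\cap\bigcap_{n<\omega}\mathcal D_n$ is cofinal in $\mathcal F_\gamma$.

For $\delta<\lambda$, let $B_\delta$ be the set of fully closed $\beta\in E$ such that, for all $n<\omega$ and $\zeta<\beta$,
the set $e_\beta[\delta]\setminus(\zeta+1)$ covers an element of $\mathcal B_n$.
As $\lambda$ is regular and uncountable and $E\s E^\kappa_{<\lambda}$, the set $E\setminus\bigcup_{\delta<\lambda}B_\delta$ is nonstationary.
So we may fix $\delta<\lambda$ for which $B_\delta$ is cofinal in $\kappa$.

Say that a pair $(\gamma,M)$ is \emph{good} iff:
\begin{itemize}
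\item $\gamma\in E^\kappa_\lambda$ is fully closed and $M\in\mathcal F_\gamma\cap\bigcap_{n<\omega}\mathcal D_n$;
\item $M\cap\lambda\ge\delta$, and $M\cap\lambda\ge g_n(\gamma)$ for all $n<\omega$.
\end{itemize}
Every fully closed $\gamma\in E^\kappa_\lambda$ belongs to a good pair. By considering one with $\sup(B_\delta\cap\gamma)=\gamma$,
we may fix $\beta\in B_\delta$ such that $\beta\in\gamma\setminus M$ for some good pair $(\gamma,M)$.
From now on, let $\gamma$ be the least ordinal for which there is a good pair $(\gamma,M)$ with $\beta\in\gamma\setminus M$.

For every $n$, the family $\mathcal F_\gamma\cap\mathcal D_n$ has a largest element $M_n$ that omits $\beta$, namely the union of all of its elements that omit $\beta$.
We have $M_{n+1}\s M_n$, and $\mathcal F_\gamma$ is well-ordered by inclusion, so the sequence $\langle M_n\mid n<\omega\rangle$ is eventually constant. Let $M$ be its eventual value.
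Then $M\in\bigcap_{n<\omega}\mathcal D_n$, and $M$ covers any set witnessing the choice of $\gamma$. Hence $(\gamma,M)$ is good.

\begin{claim} $M\s\beta$.
\end{claim}
\begin{proof} Otherwise, let $\bar\gamma:=\min(M\setminus\beta)$ and $\bar M:=M\cap\bar\gamma$. Then $\beta<\bar\gamma<\gamma$ and $\bar M=M\cap\beta$.
In particular, $\bar M$ is fully closed and $\bar M\cap\lambda=M\cap\lambda$.
We shall show that $(\bar\gamma,\bar M)$ is good, contradicting the minimality of $\gamma$.
Write $N_n:=\hull(M\cup p_n)$, so that $N_n$ is an elementary submodel with $N_n\cap\kappa=M$.

If $\bar\gamma$ were a successor ordinal or had cofinality below $\lambda$, then, since $N_0\cap\lambda$ is an ordinal, $M$ would meet the interval $[\beta,\bar\gamma)$.
So $\bar\gamma\in E^\kappa_\lambda$. As $\mathcal F_{\bar\gamma}\in N_0$, the element of $\mathcal F_{\bar\gamma}$ of index $N_0\cap\lambda$ is $N_0\cap\bar\gamma=\bar M$.
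For every $n$, we have $g_n(\bar\gamma)\in N_{n+1}\cap\lambda=\bar M\cap\lambda$.

It remains to see that $\bar\gamma$ is fully closed. Suppose that some formula defines an ordinal in $[\bar\gamma,\kappa)$ from $p_n$ and finitely many ordinals below $\bar\gamma$.
By elementarity, it does so for some choice of ordinals from $N_n\cap\bar\gamma\s\beta$. This is impossible, since $\beta$ is $p_n$-closed.
\end{proof}

As $\sup(M)\notin E$ and $\beta\in E$, it follows that $\sup(M)<\beta$.
Fix $n$ with $M=M_n$, and let $M^+$ be the successor of $M$ in $\mathcal F_\gamma\cap\mathcal D_n$.
By the maximality of $M_n$, $\beta\in M^+$. Since $\delta\s M^+$, we get that $e_\beta[\delta]\s M^+$.
As $\beta\in B_\delta$, the pair $(M,M^+)$ is a $\mathcal B_n$-hit. But $M\cap\lambda\ge g_n(\gamma)$, contradicting \eqref{eqbound}.
\end{proof}

Our first application of the lemma is to square sequences. The next definition, and that of an unbounded family, will also be used when $\lambda$ is singular.

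\begin{defn}\label{defstep} Let $\vec C$ be a $\square_\lambda$-sequence.
\begin{itemize}
\item A \emph{step of $C_\alpha$} is a set of the form $\sigma=C_\alpha\cap(\epsilon+1)$, where $\eta<\epsilon$ are consecutive elements of $C_\alpha$.
We write $\eta_\sigma:=\eta$ and $\epsilon_\sigma:=\epsilon$ for its two largest elements.
\item Given $\vec M=\langle M_\epsilon\mid\epsilon<\lambda^+\rangle$ with $M_\epsilon\s\epsilon$, a step $\sigma$ \emph{$\vec M$-hits} a set $b$ iff $b\s M_{\epsilon_\sigma}\setminus(\eta_\sigma+1)$.
It $\vec M$-hits a family $\mathcal B$ iff it $\vec M$-hits some $b\in\mathcal B$.
\end{itemize}
\end{defn}

\begin{cor}\label{squarehit} Suppose that $\square_\lambda$ holds. Then there are a $\square_\lambda$-sequence $\vec C$ and $\vec M\in\prod_{\epsilon<\kappa}[\epsilon]^{<\lambda}$ such that,
for every unbounded $\mathcal B$, there is $\gamma\in E^\kappa_\lambda$ for which $\lambda$ many steps of $C_\gamma$ $\vec M$-hit $\mathcal B$.
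\end{cor}
\begin{proof} Fix a $\square_\lambda$-sequence $\vec D$, and $\tau<\lambda$ for which $E:=\{\beta\in E^\kappa_\omega\mid\otp(D_\beta)=\tau\}$ is stationary.
Fix surjections $e_\alpha:\lambda\rightarrow\alpha+1$ with $e_\alpha(0)=\alpha$.
Let $\Delta:=\{\epsilon\in\acc(\kappa)\mid\tau<\otp(D_\epsilon)<\lambda\}$. For $\epsilon\in\Delta$, let
$$M_\epsilon:=\bigcup\{e_\alpha[\otp(D_\epsilon)]\mid\alpha\in D_\epsilon\},$$
and let $M_\epsilon:=\emptyset$ otherwise. For $\epsilon\in\Delta$, $M_\epsilon$ is a cofinal subset of $\epsilon$ of size less than $\lambda$, and $\epsilon\notin E$.
By the coherence of $\vec D$, for every $\gamma\in E^\kappa_\lambda$, $\mathcal F_\gamma:=\{M_\epsilon\mid\epsilon\in\acc(D_\gamma)\cap\Delta\}$ is a filtration of $\gamma$.
Let $\mathcal D$ be given by Lemma~\ref{hitting}.

For $\alpha\in\acc(\kappa)$, the set $G_\alpha:=\{\epsilon\in\acc(D_\alpha)\cap\Delta\mid M_\epsilon\in\mathcal D\}$ is closed in $\alpha$, by the closure property of $\mathcal D$. So
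$$C_\alpha:=\{0\}\cup G_\alpha\cup(D_\alpha\setminus\sup(G_\alpha))$$
is a subclub of $D_\alpha$. To verify coherence, let $\bar\alpha\in\acc(C_\alpha)$. Then $D_{\bar\alpha}=D_\alpha\cap\bar\alpha$ and $G_{\bar\alpha}=G_\alpha\cap\bar\alpha$.
If $\bar\alpha\le\sup(G_\alpha)$, then $G_{\bar\alpha}$ is cofinal in $\bar\alpha$, and otherwise $G_{\bar\alpha}=G_\alpha$. In both cases, $C_{\bar\alpha}=C_\alpha\cap\bar\alpha$.

Finally, if $\mathcal F_\gamma\cap\mathcal D$ has $\lambda$ many $\mathcal B$-hits, then $C_\gamma=\{0\}\cup G_\gamma$,
and each $\mathcal B$-hit is of the form $(M_{\eta_\sigma},M_{\epsilon_\sigma})$ for a step $\sigma$ of $C_\gamma$ that $\vec M$-hits $\mathcal B$.
\end{proof}

The second application gives Theorem~C.

\begin{theorem}\label{onto} Suppose that $E\s E^\kappa_{<\lambda}$ is a nonreflecting stationary set.
Then there is a sequence $\langle z_\beta:\beta\rightarrow\kappa\mid\beta<\kappa\rangle$ such that, for every $f:\kappa\rightarrow\kappa$,
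$f\cap z_\beta\neq\emptyset$ for all large enough $\beta<\kappa$. In particular, $r(\lambda)\le\lambda^+$.
\end{theorem}
\begin{proof} We may assume that $E\s\acc(\kappa)$.

\begin{claim}\label{ladders} There is $\langle L_\gamma\mid\gamma\in E^\kappa_\lambda\rangle$ such that:
\begin{itemize}
\item $L_\gamma\s\gamma$ and $|L_\gamma\cap\zeta|<\lambda$ for all $\zeta<\gamma$;
\item for every cofinal $A\s\kappa$, there are cofinally many $\gamma$ with $|L_\gamma\cap A|=\lambda$.
\end{itemize}
\end{claim}
\begin{proof} As $E$ does not reflect, each $\gamma\in E^\kappa_\lambda$ has a filtration $\mathcal F_\gamma$ with $\sup(M)\notin E$ for all $M\in\mathcal F_\gamma$.
Let $\mathcal D$ be given by Lemma~\ref{hitting}. Let $L_\gamma$ be the union of the pairwise disjoint sets $M^+\setminus(\sup(M)+1)$,
where $M\subsetneq M^+$ are consecutive in $\mathcal F_\gamma\cap\mathcal D$.
For $\zeta<\gamma$, fewer than $\lambda$ of these sets meet $\zeta$, which gives the first item.
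For the second, use the families $\{\{\alpha\}\mid\alpha\in A\setminus\zeta\}$ for $\zeta<\kappa$.
\end{proof}

\begin{claim} For every $\gamma<\kappa$, we may write $E\cap\gamma=\bigcup_{l<\omega}X_{\gamma,l}$ with $\acc(X_{\gamma,l})=\emptyset$ for all $l$.
\end{claim}
\begin{proof} This is a standard induction on $\gamma$, in which only the case $\cf(\gamma)>\omega$ needs an argument.
In that case, pick a club $C$ in $\gamma$ with $0\in C$ and $C\cap E=\emptyset$,
and let $X_{\gamma,l}$ be the union of the sets $X_{\epsilon,l}\cap(\eta,\epsilon)$ over all consecutive $\eta<\epsilon$ in $C$.
\end{proof}

For $\alpha\in X_{\gamma,l}$, let $I_{\gamma,l}(\alpha)$ be the interval $(\sup(X_{\gamma,l}\cap\alpha),\alpha]$.
For fixed $\gamma$ and $l$, these intervals are pairwise disjoint, and $I_{\gamma,l}(\alpha)$ contains a nonempty final segment of $\alpha$.
For each $\alpha\in E$, fix a surjection $e_\alpha:\lambda\rightarrow\alpha\times\alpha$. For $\gamma\in E^\kappa_\lambda$ and $(l,k)\in\omega\times\lambda$, let
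$$y_\gamma^{(l,k)}:=\{e_\alpha(k)\mid\alpha\in X_{\gamma,l}\cap L_\gamma,\ e_\alpha(k)\in I_{\gamma,l}(\alpha)\times\alpha\}.$$
This is a partial function from $\gamma$ to $\gamma$.
For every $\zeta<\gamma$, its domain has fewer than $\lambda$ points below $\zeta$.
Indeed, $|L_\gamma\cap\zeta|<\lambda$, and at most one $\alpha\in X_{\gamma,l}\setminus\zeta$ has $I_{\gamma,l}(\alpha)\cap\zeta\neq\emptyset$.

\begin{claim}\label{many} For every $f:\kappa\rightarrow\kappa$, there is $(l,k)\in\omega\times\lambda$ such that $|f\cap y_\gamma^{(l,k)}|=\lambda$ for cofinally many $\gamma\in E^\kappa_\lambda$.
\end{claim}
\begin{proof} If $\alpha\in E$ and $f[\alpha]\s\alpha$, then, since $\cf(\alpha)<\lambda$, there is $\delta<\lambda$ for which $\dom(f\cap e_\alpha[\delta])$ is cofinal in $\alpha$.
Fix a $\delta$ that works for all $\alpha$ in a cofinal set $A\s E$.
Suppose that $|L_\gamma\cap A|=\lambda$. For each $\alpha\in L_\gamma\cap A$, there is $(l,k)\in\omega\times\delta$
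such that $\alpha\in X_{\gamma,l}$ and $e_\alpha(k)\in f\cap(I_{\gamma,l}(\alpha)\times\alpha)$.
One pair $(l,k)$ serves $\lambda$ many $\alpha$, and then $|f\cap y_\gamma^{(l,k)}|=\lambda$.
By Claim~\ref{ladders} there are $\kappa$ many such $\gamma$, so one pair serves $\kappa$ many of them.
\end{proof}

Let $c:[\kappa]^2\rightarrow\omega\times\lambda$ be as in Fact~\ref{coloring}.
Given $\beta<\kappa$, enumerate $E^\kappa_\lambda\cap\beta$ injectively as $\langle\gamma_i\mid i<i^*\rangle$ with $i^*\le\lambda$, and write $y_i:=y_{\gamma_i}^{c(\gamma_i,\beta)}$.
For $s<\beta$, let $z_\beta(s):=y_i(s)$ for the least $i$ with $s\in\dom(y_i)$, and let $z_\beta(s):=0$ if there is no such $i$.
For $i\neq j$, $|\dom(y_i)\cap\dom(y_j)|<\lambda$. As $\lambda$ is regular, $|y_i\setminus z_\beta|<\lambda$ for every $i<i^*$.

Now, given $f$, let $(l,k)$ be as in Claim~\ref{many}. For all large enough $\beta$, there is $\gamma\in E^\kappa_\lambda\cap\beta$
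with $|f\cap y_\gamma^{(l,k)}|=\lambda$ and $c(\gamma,\beta)=(l,k)$, so that $f\cap z_\beta\neq\emptyset$.
By applying this to each of the $\lambda$ rows of a function from $\lambda\times\kappa$ to $\kappa$, we see that the maps $(m,s)\mapsto z_\beta(s)$ witness $r(\lambda)\le\kappa$.
\end{proof}

To derive Theorem~C, color the pair $s<\beta$ by $z_\beta(s)$. If $B$ were a counterexample,
then choosing an omitted color $f(s)$ for each $s$ would give a function $f$ disjoint from $z_\beta$ for all $\beta\in B$.

\section{A matrix of coherent trees}\label{sectrees}
In this section, $\lambda$ is any uncountable cardinal, $\kappa:=\lambda^+$, and $\vec C$ is a $\square_\lambda$-sequence.
Let $\Sigma$ be the set of all steps of all the $C_\alpha$. Note that the same step may belong to many of the $C_\alpha$.

Given a map $\varphi:\Sigma\rightarrow[\kappa]^{<\omega}$, define sets $t_\alpha\s\alpha$ by recursion on $\alpha<\kappa$.
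Let $t_0:=\emptyset$ and $t_{\alpha+1}:=t_\alpha$. For $\alpha\in\acc(\kappa)$, let
$$t_\alpha:=\bigcup\{(t_{\epsilon_\sigma}\sd\varphi(\sigma))\cap[\eta_\sigma,\epsilon_\sigma)\mid\sigma\text{ is a step of }C_\alpha\}.$$
The difference between any two of these sets is governed by finitely many values of $\varphi$, at places that do not depend on $\varphi$.

\begin{lemma}\label{finite} There are finite sets $F(\beta,\alpha)\s\Sigma$, for $\beta\le\alpha<\kappa$,
and $G(\beta,\sigma)\s\Sigma$, for $\sigma\in\Sigma$ and $\beta\in[\eta_\sigma,\epsilon_\sigma)$, such that, for every $\varphi$:
\begin{enumerate}
\item $F(\alpha,\alpha)=\emptyset$, $F(\beta,\alpha)\s\mathcal P(\alpha)$ and $G(\beta,\sigma)\s\mathcal P(\epsilon_\sigma)$;
\item $t_\alpha\cap\beta$ and $t_\beta$ agree outside $\bigcup\varphi[F(\beta,\alpha)]$;
\item if $\sigma$ is a step of $C_\alpha$, then $t_\alpha\cap\beta$ and $t_\beta\sd(\varphi(\sigma)\cap[\eta_\sigma,\beta))$ agree outside $\bigcup\varphi[G(\beta,\sigma)]$.
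\end{enumerate}
\end{lemma}
\begin{proof} We proceed by recursion on $\alpha$. Let $F(\alpha,\alpha):=\emptyset$, and $F(\beta,\alpha+1):=F(\beta,\alpha)$ for $\beta\le\alpha$.
Suppose now that $\alpha\in\acc(\kappa)$ and $\beta<\alpha$. Let $\sigma$ be the unique step of $C_\alpha$ with $\eta_\sigma\le\beta<\epsilon_\sigma$.
Let $\eta_0:=\max(\acc(\sigma)\cup\{0\})$, and list the finite set $\sigma\setminus\eta_0$ as $\eta_0<\dots<\eta_k<\epsilon_\sigma$, so that $\eta_k=\eta_\sigma$. Put
$$G(\beta,\sigma):=\{\sigma\cap(\eta_i+1)\mid0<i\le k\}\cup\bigcup_{i\le k}F(\eta_i,\beta)\cup F(\beta,\epsilon_\sigma),$$
which depends only on $\beta$ and $\sigma$, and put $F(\beta,\alpha):=G(\beta,\sigma)\cup\{\sigma\}$.

Clause~(1) is immediate, and Clause~(2) follows from Clause~(3). To verify the latter, we ignore the points of $\bigcup\varphi[G(\beta,\sigma)]$.
By the coherence of $\vec C$, $t_\alpha\cap\eta_0=t_{\eta_0}$. For $0<i\le k$, $t_\alpha$ agrees with $t_{\eta_i}$ on $[\eta_{i-1},\eta_i)$.
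On $[\eta_\sigma,\beta)$, it agrees with $t_{\epsilon_\sigma}\sd\varphi(\sigma)$.
By the induction hypothesis, $t_{\eta_i}$ agrees with $t_\beta\cap\eta_i$ for every $i\le k$, and $t_{\epsilon_\sigma}\cap\beta$ agrees with $t_\beta$.
\end{proof}

Let $T(\varphi)$ be the set of all pairs $(\alpha,t_\alpha\sd d)$ with $\alpha<\kappa$ and $d\in[\alpha]^{<\omega}$,
ordered by letting $(\beta,v)\le(\alpha,w)$ iff $\beta\le\alpha$ and $v=w\cap\beta$.
By Lemma~\ref{finite}(2), after identifying $(\alpha,w)$ with the characteristic function of $w$ on $\alpha$, this is a uniformly coherent tree of height $\kappa$.
Its levels have size less than $\kappa$, and every node has extensions on all higher levels.
Every node has two immediate successors, so a cofinal branch would give an antichain of size $\kappa$.
Thus $T(\varphi)$ is a $\kappa$-Souslin tree iff it has no antichains of size $\kappa$.

\begin{theorem}\label{main} Suppose that $\theta<\lambda$ is an infinite cardinal with $r(\theta,\kappa)\le\kappa$, and that $\vec M\in\prod_{\epsilon<\kappa}[\epsilon]^{\le\theta}$.
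If there are no uniformly coherent $\kappa$-Souslin trees, then there is an unbounded family $\mathcal B$ satisfying the following.
\begin{enumerate}
\item If $\lambda$ is regular, then for every $\gamma\in\acc(\kappa)$, fewer than $\lambda$ steps of $C_\gamma$ $\vec M$-hit $\mathcal B$.
\item If $\theta$ is regular and $\cf(\lambda)<\theta$, then there are only boundedly many $\alpha\in\acc(\kappa)$ such that
$\cf(\alpha)\neq\cf(\lambda)$, $|C_\alpha|\le\theta$, and cofinally many steps of $C_\alpha$ $\vec M$-hit $\mathcal B$.
\end{enumerate}
\end{theorem}
\begin{proof} Fix subsets $\langle a_\iota\mid\iota<\theta^+\rangle$ of $\theta$, none of which is covered by finitely many of the others. An independent family will do.
If $\theta$ is regular, then choose them instead to be of size $\theta$ with pairwise intersections of size less than $\theta$.

Using Lemma~\ref{finite}(1), define $h:\Sigma\rightarrow\theta^+$ by recursion on $\epsilon_\sigma$, in such a way that:
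\begin{itemize}
\item[(a)] $h(\sigma)\notin h[G(\beta,\sigma)]$ for every $\beta\in M_{\epsilon_\sigma}\setminus\eta_\sigma$;
\item[(b)] if $|\sigma|\le\theta$, then $h(\sigma)\neq h(\sigma')$ for every step $\sigma'$ that is a proper initial segment of $\sigma$.
\end{itemize}
This is possible because at most $\theta$ values are forbidden for each $\sigma$.

Our matrix is indexed by $X:=(\theta\times\theta)\times\theta^+$, and its rows by $\theta\times\theta$.
As $r(\theta,\kappa)\le\kappa$, there is a sequence $\langle z_\xi\mid\xi<\kappa\rangle$ of partial functions from $X$ to $[\kappa]^{<\omega}$
such that every $f:X\rightarrow[\kappa]^{<\omega}$ is met in every row by $z_\xi$ for cofinally many $\xi$.
For each $\epsilon<\kappa$, fix a surjection $\pi_\epsilon:\theta\rightarrow M_\epsilon\cup\{0\}$.
For $x=(m,j,s)$ in $X$, define $\varphi^x:\Sigma\rightarrow[\kappa]^{<\omega}$ via
$$\varphi^x(\sigma):=\begin{cases}
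z_\xi(x),&\text{if }m\in a_{h(\sigma)}\text{ and }x\in\dom(z_\xi)\text{ for }\xi:=\pi_{\epsilon_\sigma}(j);\\
\emptyset,&\text{otherwise.}\end{cases}$$
Write $\langle t^x_\alpha\mid\alpha<\kappa\rangle$ for the sequence derived from $\varphi^x$.
By our hypothesis, each $T(\varphi^x)$ has an antichain $A^x$ of size $\kappa$.

Let $\delta\in E^\kappa_{\theta^+}$. For every $x\in X$, pick $u^x_\delta\in A^x$ of height at least $\delta$.
As $|X|<\kappa$, there is $\beta_\delta<\kappa$ above the heights of all of these nodes. Fix $f_\delta:X\rightarrow[\beta_\delta]^{<\omega}$ such that
\begin{equation}\label{eqnode}
u^x_\delta\le(\beta_\delta,t^x_{\beta_\delta}\sd f_\delta(x))\text{ for all }x\in X.
\end{equation}
Pick $\xi_\delta>\beta_\delta$ such that $z_{\xi_\delta}$ meets $f_\delta$ in every row.
For each $(m,j)\in\theta\times\theta$, let $x_\delta(m,j)$ be a point of the form $(m,j,s)$ at which the two functions agree, and let
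$$d_\delta(m,j):=f_\delta(x_\delta(m,j))\cap\delta.$$
The set $Y_\delta:=\bigcup_{m,j<\theta}d_\delta(m,j)$ has size at most $\theta$, so it is bounded in $\delta$.

By Fodor's lemma, there are $\zeta<\kappa$ and a cofinal $S\s E^\kappa_{\theta^+}$ such that $Y_\delta\s\zeta$ for all $\delta\in S$.
Write $\zeta$ as the union of a $\s$-increasing sequence $\langle R_i\mid i<\cf(\lambda)\rangle$ of sets of size less than $\lambda$.
By passing to a cofinal subset of $S$, we may assume that:
\begin{itemize}
\item $\xi_\delta<\delta'$ for all $\delta<\delta'$ in $S$;
\item for some $s^*<\theta^+$, all the points $x_\delta(m,j)$ with $\delta\in S$ lie in the set $X^*:=(\theta\times\theta)\times s^*$;
\item if $\lambda$ is regular, then there is $i^*<\lambda$ such that $Y_\delta\s R_{i^*}$ for all $\delta\in S$.
\end{itemize}
Set $b_\delta:=\{\delta,\beta_\delta,\xi_\delta\}$. We shall show that $\mathcal B:=\{b_\delta\mid\delta\in S\}$ is as required.

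For $\gamma<\kappa$ and $i<\cf(\lambda)$, let
$$S(\gamma,i):=\{\delta\in S\mid\exists x\in X^*\ \exists d\in[R_i\cap\gamma]^{<\omega}\ u^x_\delta\le(\gamma,t^x_\gamma\sd d)\}.$$

\begin{claim}\label{small} $|S(\gamma,i)|<\lambda$.
\end{claim}
\begin{proof} For a fixed $x$, the nodes $u^x_\delta$ for $\delta\in S$ have distinct heights and belong to the antichain $A^x$.
So each pair $(x,d)$ is a witness for at most one $\delta$. There are fewer than $\lambda$ such pairs.
\end{proof}

Whenever a step $\sigma$ $\vec M$-hits $b_\delta$, fix $j(\sigma,\delta)<\theta$ such that $\pi_{\epsilon_\sigma}(j(\sigma,\delta))=\xi_\delta$.

\begin{claim}\label{catch} Suppose that $\delta\in S$, that $\sigma$ is a step of $C_\alpha$ which $\vec M$-hits $b_\delta$, and that $\alpha\le\gamma<\kappa$. Suppose also that
$$m\in a_{h(\sigma)}\setminus\bigcup\{a_{h(\sigma')}\mid\sigma'\in G(\beta_\delta,\sigma)\cup F(\alpha,\gamma)\}$$
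and $d_\delta(m,j(\sigma,\delta))\s R_i$. Then $\delta\in S(\gamma,i)$.
\end{claim}
\begin{proof} Write $x:=x_\delta(m,j(\sigma,\delta))$ and $\beta:=\beta_\delta$, and note that $\eta_\sigma<\delta<\beta<\epsilon_\sigma$.
By the choice of $m$, we have $\varphi^x(\sigma)=z_{\xi_\delta}(x)=f_\delta(x)$,
while $\varphi^x(\sigma')=\emptyset$ for all $\sigma'\in G(\beta,\sigma)\cup F(\alpha,\gamma)$. So, by Lemma~\ref{finite},
$$t^x_\gamma\cap\beta=t^x_\alpha\cap\beta=t^x_\beta\sd(f_\delta(x)\setminus\eta_\sigma).$$
Let $d:=f_\delta(x)\cap\eta_\sigma$. Then $d\s d_\delta(m,j(\sigma,\delta))\s R_i$ and $(t^x_\gamma\sd d)\cap\beta=t^x_\beta\sd f_\delta(x)$.
By \eqref{eqnode}, $u^x_\delta\le(\gamma,t^x_\gamma\sd d)$.
\end{proof}

(1) Suppose that $\lambda$ is regular, and that $\sigma$ is a step of $C_\gamma$ which $\vec M$-hits $b_\delta$ for some $\delta\in S$.
By (a), there is $m\in a_{h(\sigma)}$ that lies in no $a_{h(\sigma')}$ with $\sigma'\in G(\beta_\delta,\sigma)$.
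Claim~\ref{catch}, with $\alpha:=\gamma$, gives $\delta\in S(\gamma,i^*)$.
Distinct steps of $C_\gamma$ cannot $\vec M$-hit the same $b_\delta$, so the conclusion follows from Claim~\ref{small}.

(2) Suppose that $\theta$ is regular and $\cf(\lambda)<\theta$. Whenever $\sigma$ $\vec M$-hits $b_\delta$ for some $\delta\in S$, we may then fix $i(\sigma,\delta)<\cf(\lambda)$ such that
$$a(\sigma,\delta):=\{m\in a_{h(\sigma)}\mid d_\delta(m,j(\sigma,\delta))\s R_{i(\sigma,\delta)}\}$$
has size $\theta$. Towards a contradiction, suppose that cofinally many $\alpha$ are as in Clause~(2).
For each of them, since $\cf(\alpha)\neq\cf(\lambda)$, there is $i<\cf(\lambda)$ such that cofinally many steps $\sigma$ of $C_\alpha$ $\vec M$-hit some $b_\delta$ with $i(\sigma,\delta)\le i$.
Fix an $i$ that works for all $\alpha$ in a set $W$ of size $\lambda$, and fix $\gamma<\kappa$ above $\sup(W)$.

Let $\alpha\in W$. By (b), $h$ is injective on the steps of $C_\alpha$, so all but finitely many of them satisfy $h(\sigma)\notin h[F(\alpha,\gamma)]$.
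Suppose that such a step $\sigma$ $\vec M$-hits $b_\delta$, with $i(\sigma,\delta)\le i$.
Recalling (a), we have $h(\sigma)\neq h(\sigma')$ for each of the finitely many $\sigma'\in G(\beta_\delta,\sigma)\cup F(\alpha,\gamma)$.
By almost disjointness, some $m\in a(\sigma,\delta)$ lies in none of the sets $a_{h(\sigma')}$. By Claim~\ref{catch}, $\delta\in S(\gamma,i)$.

It follows that $\sup(S(\gamma,i)\cap\alpha)=\alpha$ for every $\alpha\in W$. So $|S(\gamma,i)|\ge\lambda$, contradicting Claim~\ref{small}.
\end{proof}

\section{Applications}

\begin{cor}\label{double} Suppose that $\mu$ is an infinite cardinal, $r(\mu)\le\mu^{++}$, and $\square_{\mu^+}$ holds.
Then there is a uniformly coherent $\mu^{++}$-Souslin tree.
\end{cor}
\begin{proof} Let $\vec C$ and $\vec M$ be given by Corollary~\ref{squarehit} for $\lambda:=\mu^+$.
By Proposition~\ref{bounds}(1), $r(\mu,\mu^{++})\le\mu^{++}$.
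If there were no such tree, then Theorem~\ref{main}(1), with $\theta:=\mu$, would contradict the choice of $\vec C$ and $\vec M$.
\end{proof}

Theorem~A follows from Corollary~\ref{double} and Theorem~\ref{onto}.
Theorem~B follows from Corollary~\ref{double} and Clauses (3)--(5) of Proposition~\ref{bounds}.
Corollary~2 follows from Corollary~\ref{double}, Proposition~\ref{bounds}(2), and Jensen's theorem on the failure of square.

We now turn to singular cardinals.

\begin{theorem}\label{singular} Suppose that $\mu$ is a singular cardinal, $\lambda\in\{\mu,\mu^+\}$, and $\square_\lambda$ holds. Write $\kappa:=\lambda^+$.
If cofinally many regular $\theta<\mu$ satisfy $r(\theta)\le\kappa$ and $\cf([\kappa]^{\theta^+},{\s})=\kappa$,
then there is a uniformly coherent $\kappa$-Souslin tree.
\end{theorem}
\begin{proof} Fix one such $\theta_0>\cf(\mu)$. Let $\langle K_\xi\mid\xi<\kappa\rangle$ list a cofinal subfamily of $[\kappa]^{\theta_0^+}$, with each member repeated cofinally often.
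Let $\Theta$ be a cofinal subset of $\mu$ of order-type $\cf(\mu)$ consisting of regular cardinals $\theta>\theta_0$ as in the hypothesis.
By Proposition~\ref{bounds}(1), $r(\theta,\kappa)\le\kappa$ for all $\theta\in\Theta$.

If $\lambda=\mu^+$, let $\vec C$ and $\vec N$ be given by Corollary~\ref{squarehit}.
If $\lambda=\mu$, let $\vec C$ be any $\square_\lambda$-sequence, and let $N_\epsilon:=\epsilon$ for all $\epsilon<\kappa$.
In both cases $|N_\epsilon|\le\mu$, so $N_\epsilon$ is the union of a $\s$-increasing sequence $\langle N^\theta_\epsilon\mid\theta\in\Theta\rangle$ with $|N^\theta_\epsilon|\le\theta$.
Define $\vec M^\theta\in\prod_{\epsilon<\kappa}[\epsilon]^{\le\theta}$ via
$$M^\theta_\epsilon:=\epsilon\cap\bigcup\{K_\xi\mid\xi\in N^\theta_\epsilon\}.$$

Towards a contradiction, suppose that there are no uniformly coherent $\kappa$-Souslin trees.
For each $\theta\in\Theta$, let $\mathcal B_\theta$ be given by Theorem~\ref{main} for $\theta$ and $\vec M^\theta$.
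For every $\zeta<\kappa$, pick $b^\theta_\zeta\in\mathcal B_\theta$ with $\min(b^\theta_\zeta)>\zeta$ for all $\theta\in\Theta$,
and then pick $\xi_\zeta<\kappa$ such that $\bigcup_{\theta\in\Theta}b^\theta_\zeta\s K_{\xi_\zeta}\cap\xi_\zeta$.
Call a step $\sigma$ \emph{long} iff there is $\zeta\ge\eta_\sigma$ with $\xi_\zeta\in N_{\epsilon_\sigma}$.
A long step $\vec M^\theta$-hits $\mathcal B_\theta$ for all large enough $\theta\in\Theta$.

Suppose first that $\lambda=\mu^+$. The family $\{\{\zeta,\xi_\zeta\}\mid\zeta<\kappa\}$ is unbounded, so some $C_\gamma$ has $\lambda$ many long steps.
For some $\theta\in\Theta$, $\lambda$ many of them $\vec M^\theta$-hit $\mathcal B_\theta$. This contradicts Theorem~\ref{main}(1).

Suppose now that $\lambda=\mu$. Let $D$ be the club of ordinals closed under $\zeta\mapsto\xi_\zeta$.
There are stationarily many $\alpha\in\acc(\kappa)$ such that $\cf(\alpha)\neq\cf(\lambda)$ and $|D\cap[\zeta,\alpha)|=\lambda$ for all $\zeta<\alpha$.
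For any such $\alpha$, we have $\otp(C_\alpha)<\lambda$.
So, for cofinally many steps $\sigma$ of $C_\alpha$, the interval $[\eta_\sigma,\epsilon_\sigma)$ contains two points of $D$. Every such step is long.
As $\cf(\alpha)\neq\cf(\lambda)$, there is $\theta\in\Theta$ with $\theta\ge|C_\alpha|$ such that cofinally many steps of $C_\alpha$ $\vec M^\theta$-hit $\mathcal B_\theta$.
One $\theta$ serves cofinally many $\alpha$. This contradicts Theorem~\ref{main}(2).
\end{proof}

Corollary~1 is a consequence of the next result.

\begin{cor}
\begin{enumerate}
\item If $\mu$ is regular and uncountable, and neither $\mu^+$ nor $\mu^{++}$ is Mahlo in $L$, then there is a uniformly coherent $\mu^{++}$-Souslin tree.
\item If $L$ has no Mahlo cardinals, then there is a uniformly coherent $\lambda^+$-Souslin tree for every cardinal $\lambda\ge\aleph_2$ that is not weakly inaccessible.
\item If $L$ has no inaccessible cardinals, then there is a uniformly coherent $\kappa$-Souslin tree for every regular cardinal $\kappa\ge\aleph_3$.
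\end{enumerate}
\end{cor}
\begin{proof} (1) Both $\square_\mu$ and $\square_{\mu^+}$ hold, so Theorem~A applies.

(2) By Clause~(1), we may assume that $\lambda\in\{\mu,\mu^+\}$ for a singular $\mu$. We verify the hypotheses of Theorem~\ref{singular}, writing $\kappa:=\lambda^+$.
As $0^\sharp$ does not exist, Jensen's covering lemma (see \cite{devlin}) shows that every uncountable set of ordinals is covered by a constructible set of the same size.
It follows that $L$ computes $\mu^+$ correctly, and so $\square_\mu$ holds.
Since $L$ has only $\kappa$ many bounded subsets of $\kappa$, it also follows that $\cf([\kappa]^{\theta^+},{\s})=\kappa$ for every infinite $\theta<\mu$.
Finally, $\square_\theta$ holds for every regular uncountable $\theta$.
This gives $\square_{\mu^+}$ and, by Theorem~\ref{onto}, $r(\theta)\le\theta^+$ for every regular uncountable $\theta<\mu$.

(3) A weakly inaccessible cardinal is inaccessible in $L$. So there are none, and Clause~(2) covers every regular $\kappa\ge\aleph_3$.
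\end{proof}

\section{Some open problems}
The only regular cardinal above $\aleph_1$ at which our results leave room for the Souslin hypothesis to have no large cardinal strength is $\aleph_2$.

\begin{q} Does $\square_{\aleph_1}$ entail the existence of an $\aleph_2$-Souslin tree?
\end{q}

By Corollary~\ref{double}, a counterexample must satisfy $r(\aleph_0)>\aleph_2$. In particular, both $\non(\mathcal M)$ and $\mathfrak b_{\aleph_1}$ would be at least $\aleph_3$.

The proof of Theorem~\ref{main}(1) uses only the coherence of $\vec C$. The bound on order-types enters through Corollary~\ref{squarehit}.

\begin{q} May $\square_{\mu^+}$ be weakened to $\square(\mu^{++})$ in Corollary~\ref{double}?
\end{q}

An affirmative answer would settle \cite[Question~6.1]{ideal} in full, and would show that the weakly compact cardinal in the Laver--Shelah theorem is optimal.

\begin{q} Suppose that $L$ has no Mahlo cardinals and that $\lambda$ is weakly inaccessible. Must there be a $\lambda^+$-Souslin tree?
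\end{q}

\end{document}
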